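\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{sublemma}{}[theorem]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rk}{rank}
\newcommand{\GF}{\mathrm{GF}(2)}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bu}{{\bullet}}
\newcommand{\ci}{{\circ}}
\newcommand{\st}{{\ast}}

\begin{document}

\title{Matchings, delta-matroids and Pfaffian graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
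\maketitle

\begin{abstract}
A graph is Pfaffian if its edges can be oriented so that a single Pfaffian counts its perfect matchings. We prove that there is a deterministic polynomial-time algorithm that decides whether an arbitrary graph is Pfaffian, and finds such an orientation when it is. More generally, for fixed $k$, we can decide in polynomial time whether a polynomial of degree $k$ over $\GF$ vanishes on all perfect matchings of a graph, on all common bases of two binary matroids, or on all feasible sets of a binary delta-matroid. The main step is a local-to-global theorem for the matrices that represent even delta-matroids. The proof gives no explicit bound on the exponent of the running time.
\end{abstract}

\section{Overview}

Kasteleyn~\cite{Kas} showed that the edges of a plane graph can be oriented so that all perfect matchings contribute with the same sign to the Pfaffian of its skew-symmetric adjacency matrix. An orientation with this property is called \emph{Pfaffian}, as is a graph that has one. The perfect matchings of such a graph can be counted with one determinant, so it is natural to ask how far beyond plane graphs the property extends. Norine~\cite{Nor} gave a topological answer: a graph is Pfaffian exactly when it can be drawn in the plane so that every perfect matching crosses itself an even number of times. This does not give an efficient test, and whether one exists is a long-standing question (see Thomas's survey~\cite{Tho}).

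For bipartite graphs the question is P\'olya's permanent problem. Little~\cite{Lit} found the obstruction, and Vazirani and Yannakakis~\cite{VY} showed that recognition is equivalent to detecting an even directed cycle. McCuaig~\cite{McC} and Robertson, Seymour and Thomas~\cite{RST} then obtained a polynomial-time algorithm from a structure theorem. Miranda and Lucchesi~\cite{ML} treated near-bipartite graphs. For general graphs no structure theorem is known, and Norine and Thomas~\cite{NT} found an infinite family of minimally non-Pfaffian graphs. The work closest to ours is that of Pant and Singh~\cite{PS}, who recently placed recognition in $\mathsf{coRP}$ by testing whether a polynomial recording the matchings of the wrong sign is zero. They left the existence of a deterministic algorithm as their main open question, and suggested derandomising this test.

The purpose of this paper is to prove that \emph{Pfaffian graphs can be recognised, and given a Pfaffian orientation, in deterministic polynomial time} (Theorem~\ref{t.pfaff}). The sign of a perfect matching is determined by a quadratic function of its edges, and this is the only fact about signs that we use. We show that, for each fixed $k$, one can find polynomially many perfect matchings such that every polynomial of degree at most $k$ over $\GF$ that vanishes on these vanishes on all perfect matchings (Theorem~\ref{t.rep}). The same holds for the common bases of two binary matroids, and hence for the feasible sets of a binary delta-matroid and the spanning quasi-trees of a ribbon graph.

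Chun, Moffatt, Noble and Rueckriemen~\cite{CMNR} argue that questions arising from embedded graphs are often best understood through delta-matroids. We take that route. The perfect matchings of a graph are encoded by its Tutte matrix, which represents an even delta-matroid~\cite{Bou89}, and our main technical result, Theorem~\ref{t.main}, is about arbitrary matrices of this kind. It says that, provided certain small submatrices have the largest rank possible, an algebraic relation that survives every change to a few variables survives a change to all of them. The rank hypothesis takes the place of a structure theorem.

Several of the supporting ideas are borrowed. Algebraic methods in characteristic two were applied to even directed cycles by Bj\"orklund, Husfeldt and Kaski~\cite{BHK}. Improving an evaluation of the Tutte matrix by local changes is due to Geelen~\cite{Gee}, and making many determinants non-zero at once appears in work of Harvey, Karger and Murota~\cite{HKM}. Translating a polynomial so that it acquires a monomial in few variables is a technique of Agrawal, Saha and Saxena~\cite{ASS}. Our limit argument is modelled on the use of indiscernible sequences in model theory.

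Section~\ref{s2} contains background on delta-matroids and parity bases. In Section~\ref{s3} we state the local-to-global theorem and turn a sequence of counterexamples into a family of algebraic varieties. In Section~\ref{s4} we show that no such family exists. Section~\ref{s5} gives the algorithm, and Section~\ref{s6} its applications.

\section{Delta-matroids and parity bases}\label{s2}

All fields in Sections~\ref{s2}--\ref{s5} have characteristic two, so there are no signs. For a set $A$ we write $x^A$ for $\prod_{e\in A}x_e$. For column vectors $u$ and $v$ we write $u\wedge v$ for $uv^T+vu^T$.

\subsection{Representable delta-matroids}

For a matrix $C$, let $C[X,Y]$ be the submatrix with rows $X$ and columns $Y$, and let $C[X]=C[X,X]$. If $C$ is symmetric, then the sets $X$ for which $C[X]$ is non-singular are the feasible sets of a delta-matroid $D(C)$. A delta-matroid is \emph{binary} if it is a twist of some $D(C)$ with $C$ over $\GF$. The spanning quasi-trees of a ribbon graph are the feasible sets of a binary delta-matroid whose representation is easily written down (see~\cite{Bou88} and~\cite[Section~5.7]{CMNR}).

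A symmetric matrix $C$ with zero diagonal is \emph{alternating}. In this case $D(C)$ is even and $\det C[X]=(\Pf C[X])^2$.

\subsection{Parity bases}

A \emph{parity system} is a finite set $E$ together with vectors $b_e,b'_e\in\GF^n$ for each $e\in E$. A subset $P$ of $E$ is a \emph{parity basis} if its $2|P|$ vectors form a basis of $\GF^n$. Following Lov\'asz~\cite{Lov}, let $M(x)=\sum_{e}x_e\,b_e\wedge b'_e$. Then
\begin{equation}\label{e.lov}
\Pf M(x)=\sum_{P\text{ a parity basis}}x^P .
\end{equation}

\begin{example}\label{ex.graph}
Let $G$ be a graph on $n$ vertices, and let $b_e$ and $b'_e$ be the unit vectors of the ends of the edge $e$. The parity bases are the perfect matchings, and $M(x)$ is the Tutte matrix.
\end{example}

\begin{example}\label{ex.mat}
Let $B_1$ and $B_2$ be binary matrices with $r$ rows and with columns indexed by $E$. Let $b_e$ be column $e$ of $B_1$ followed by $r$ zeros, and let $b'_e$ be $r$ zeros followed by column $e$ of $B_2$. When both matrices have rank $r$, the parity bases are the common bases of their matroids.

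Take $B_1=(1\mid C)$ and $B_2=(1\mid 1)$, where $1$ denotes an identity matrix. A common basis consists of a feasible set of $D(C)$, taken from the second block, and its complement, taken from the first. So this example includes all binary delta-matroids.
\end{example}

\subsection{Paired matrices and shifts}

\begin{definition}
A \emph{paired matrix} is an alternating matrix $H$ whose index set is partitioned into a set $I$ of \emph{terminals} and a collection $S$ of two-element sets, called \emph{pairs}.
\end{definition}

When indexing submatrices, we identify a set of pairs with its union. We let $V_X$ be the space of vectors supported on $X$, and write $H(v,w)$ for $v^THw$.

Let $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For $R\subseteq S$, take new indeterminates $t_e$, for $e\in R$. Let $T$ be the matrix with diagonal block $t_eJ$ at each $e\in R$ and zeros elsewhere; we use the same letter for its restriction to $R$. The \emph{shift} of $H$ at $R$ is the paired matrix
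\begin{equation}\label{e.shift}
H^R:=H(1+TH)^{-1}=H+H[\,\cdot\,,R]\;T(1+H[R]T)^{-1}\,H[R,\,\cdot\,].
\end{equation}
If $R$ and $R'$ are disjoint, then $(H^R)^{R'}=H^{R\cup R'}$. Setting $t_e=0$ in $H^R$ gives $H^{R-e}$, and shifting at $R$ commutes with deleting indices outside $R$. If $p,p'\in V_e$ satisfy $p^TJp'=1$, then
\begin{equation}\label{e.one}
H^e=H+s\,(Hp\wedge Hp'),\qquad\text{where } s=t_e/(1+t_eH(p,p')).
\end{equation}

Let $\Delta=\sum_{A\subseteq R}t^A\Pf H[A]$. By expanding $\Pf(T^{-1}+H[R])$ and taking Schur complements, we obtain
\begin{equation}\label{e.pf}
\det(1+H[R]T)=\Delta^2\qquad\text{and}\qquad
\Delta\Pf H^R[Y]=\sum_{A\subseteq R}t^A\Pf H[A\cup Y]
\end{equation}
for every set $Y$ of indices outside $R$. Thus $Y$ is feasible in $D(H^R)$ if and only if it can be made feasible in $D(H)$ by adding pairs from $R$.

Given a parity system, let $W$ be the matrix whose columns are all of the vectors $b_e$ and $b'_e$. If $M(a)$ is non-singular, then $H_a:=W^TM(a)^{-1}W$ is a paired matrix with one pair for each element of $E$. For $t$ supported on $R$ we have $M(a+t)=M(a)+WTW^T$, and so
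\begin{equation}\label{e.trans}
H_{a+t}=H_a^R\qquad\text{and}\qquad \det M(a+t)=\det M(a)\det(1+H_a[R]T).
\end{equation}

Let $q=\sum_Aq_A z^A$ be a multilinear polynomial over $\GF$ in variables indexed by $E$, and let $q(P)$ denote its value at the indicator vector of $P$. By~\eqref{e.pf} and~\eqref{e.trans}, the coefficient of $t^A$ in $\Pf M(x+t)$ is $\Pf M(x)\Pf H_x[A]$. Hence~\eqref{e.lov} gives
\begin{equation}\label{e.fq}
f_q(x):=\sum_{P\text{ a parity basis}}q(P)\,x^P=\Pf M(x)\sum_Aq_A\,x^A\Pf H_x[A].
\end{equation}
Our task will be to decide whether $f_q$ is zero.

\section{Limits of paired matrices}\label{s3}

\subsection{A local-to-global theorem}

\begin{definition}
A paired matrix $H$ is \emph{$N$-stable} if $\rk H[X,Y]=\rk H^S[X,Y]$ whenever $X$ and $Y$ are disjoint sets of at most $N$ pairs each.
\end{definition}

Specialising a variable cannot increase a rank, so $H^R[X,Y]$ then has this same rank for every $R\subseteq S$.

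\begin{theorem}\label{t.main}
Let $\varphi$ be a polynomial over $\GF$ in the entries of an alternating matrix indexed by a finite set $I$. Then there is an integer $N$ with the following property. If $H$ is an $N$-stable paired matrix with terminals $I$ and pairs $S$, and $\varphi(H^R[I])=0$ for all $R\subseteq S$ with $|R|\le N$, then $\varphi(H^S[I])=0$.
\end{theorem}

\begin{example}
Stability cannot be omitted. Take terminals $a,b$ and pairs $\{u_i,v_i\}$ for $1\le i\le n$. Let $H$ be the adjacency matrix of the graph with edges $au_1,v_1u_2,\dots,v_nb$. The $(a,b)$-entry of $H^R$ is $t_1\cdots t_n$ when $R=S$, and is zero otherwise.
\end{example}

From here until the end of Section~\ref{s4}, we assume that Theorem~\ref{t.main} fails for some $\varphi$.

\subsection{Varieties from counterexamples}

Let $\FF$ be the algebraic closure of $\GF$. A \emph{generic point} of an irreducible variety over $\FF$ is a point, over an extension field, whose only polynomial relations over $\FF$ are those of the variety. Both the transcendence degree of its coordinates and the dimension of the tangent space at it equal the dimension of the variety.

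A \emph{word} is a finite string of the letters $\bu$ and $\ci$. We associate with a word the paired matrices that have terminals $I$ and one pair for each letter $\bu$, the pairs being ordered as in the word. A letter $\ci$ will record a pair that has been deleted without being shifted. We write $X<Y$ if every pair in $X$ precedes every pair in $Y$.

\begin{lemma}\label{l.limit}
There are a function $\rho$ and irreducible varieties $\V(\omega)$ of paired matrices over $\FF$, one for each word $\omega$, such that $\varphi$ vanishes on $\V(\ci)$ but not on $\V(\emptyset)$, and such that the following hold for every generic point $H$ of $\V(\omega)$.
\begin{enumerate}
\item\label{lim1} Deleting a pair $e$ from $H$ gives a generic point of $\V(\omega')$, where $\omega'$ is obtained by changing the letter of $e$ to $\ci$.
\item\label{lim2} Deleting a pair $e$ from $H^e$ gives a generic point of $\V(\omega'')$, where $\omega''$ is obtained by erasing the letter of $e$.
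\item\label{lim3} If $X<Y$, then $\rk H[X,Y]=\rho(|X|,|Y|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $N$, take a counterexample $H$ over a field containing $\FF$. By deleting pairs, we may assume that $\varphi(H^S[I])\ne0$ but $\varphi(H^R[I])=0$ for every proper subset $R$ of $S$. Then $|S|>N$. Order $S$ arbitrarily. Given a word $\omega$ and a set $Z\subseteq S$ with one pair for each letter, let $Z_\bu$ consist of the pairs in the positions of the letters $\bu$, and put
\[H_{\omega,Z}=H^{S-Z}[I\cup Z_\bu].\]

A \emph{test} is a word $\omega$ together with a polynomial $g$ over $\FF$ in the entries of such a matrix. Its \emph{outcome} on $Z$ is whether or not $g(H_{\omega,Z})=0$. There are countably many tests, and we enumerate them. By Ramsey's theorem, for every $\ell$ some counterexample with $N\ge \ell$ has a set of $\ell$ pairs within which the outcome of each of the first $\ell$ tests is independent of $Z$. Pass to a subsequence of these sets on which the outcome of every test is eventually constant. For each $\omega$, the polynomials that eventually vanish form a prime ideal. Let $\V(\omega)$ be its variety.

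The assertion about $\varphi$ is immediate. Whether a given polynomial vanishes after the operation in~\eqref{lim1} or~\eqref{lim2} is decided by finitely many tests for $\omega$. These operations take $H_{\omega,Z}$ to $H_{\omega',Z}$ and to $H_{\omega'',Z-e}$, respectively, so~\eqref{lim1} and~\eqref{lim2} hold. Finally, stability gives $\rk H^{S-Z}[X,Y]=\rk H^{S-(X\cup Y)}[X,Y]$. Hence the rank in~\eqref{lim3} equals the corresponding rank for the word $\bu^{|X|+|Y|}$.
\end{proof}

Setting $t_e=0$ shows that $\V(\omega')\subseteq\V(\omega'')$. In other words, inserting a letter $\ci$ can only shrink the variety. Descending chains of varieties stabilise, so we may introduce a third letter $\st$, standing for a run of letters $\ci$ so long that lengthening the runs makes no further difference. Lemma~\ref{l.limit} holds for these words too, with $\st\ci=\ci\st=\st\st=\st$. Let
\[\U_n=\V((\st\bu)^n\st).\]
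This is contained in $\V(\omega)$ for every word $\omega$ with $n$ letters $\bu$. Deleting a pair from a generic point of $\U_n$, with or without first shifting at it, gives a generic point of $\U_{n-1}$.

\subsection{Dependent rows}

Let $\rho(i,\infty)=\max_j\rho(i,j)$ and $\rho(\infty,j)=\max_i\rho(i,j)$. By submodularity of rank, the differences $\rho(i+1,\infty)-\rho(i,\infty)$ are non-increasing, so they have an eventual value $\sigma^+\in\{0,1,2\}$. Define $\sigma^-$ in the same way from $\rho(\infty,j)$. Choose $i_0$ so that both sequences of differences are constant from $i_0$ onwards. Then choose $r_0\ge i_0$ so that $\rho(i,r_0)=\rho(i,\infty)$ and $\rho(r_0,i)=\rho(\infty,i)$ for all $i\le i_0+2$.

Let $H$ be a generic point of some $\V(\omega)$. Fix sets $X_0<Y_0$ of $r_0$ pairs each, which we call \emph{anchors}, and let $X_1$ and $Y_1$ consist of their first $i_0$ members. A pair $f$ is \emph{inner} if $X_0<f<Y_0$. For such a pair, let
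\begin{align*}
P_f^+&=\{v\in V_f\mid H(v+y,V_{Y_0})=0\text{ for some }y\in V_{X_1}\},\\
P_f^-&=\{v\in V_f\mid H(v+y,V_{X_0})=0\text{ for some }y\in V_{Y_1}\}.
\end{align*}
Then $\dim P_f^\pm=2-\sigma^\pm$. When $\sigma^+=1$, we choose a vector $p_f$ spanning $P_f^+$ and a corresponding vector $y_f\in V_{X_1}$. Each part of the next lemma has a mirror image for $P^-$.

\begin{lemma}\label{l.rows}
Let $f$ be an inner pair and let $Q$ be a set of inner pairs.
\begin{enumerate}
\item\label{rows1} If $z\in V_{X_1\cup f}$ and $H(z,V_{Y_0})=0$, then $H(z,V_g)=0$ for every $g>f$.
\item\label{rows2} Suppose that sufficiently many pairs, in terms of $|Q|$, come after $Q$. If $v\in V_Q$ and $H(v,V_g)=0$ for all $g>Q$, then $v\in\bigoplus_{h\in Q}P_h^+$.
\item\label{rows3} If $\sigma^+=1$, then $H(p_f,p_h)=H(y_f,p_h)$ for every inner pair $h\ne f$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the choice of $r_0$, adding the columns of $g$ to $H[X_1\cup f,Y_0]$ does not increase its rank. This gives~\eqref{rows1}.

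For~\eqref{rows2}, restrict all rows to the pairs after $Q$, and send each $v\in V_Q$ to its row modulo the span of the rows of $X_1$. This linear map has rank $\sigma^+|Q|$. By~\eqref{rows1}, its kernel contains $\bigoplus P_h^+$, and the dimensions agree.

For $h>f$, Item~\eqref{rows3} follows from~\eqref{rows1}. Suppose that $h<f$, put $z=p_f+y_f$, and choose $p'_h\in V_h$ with $p_h^TJp'_h=1$. Restrict all rows to $Y_0$. By~\eqref{e.one}, the row of $z$ in $H^h$ is a non-zero multiple of
\[H(z,p_h)\,H(p'_h,\cdot)+H(z,p'_h)\,H(p_h,\cdot).\]
By Lemma~\ref{l.limit}, $H^h[X_1\cup f,Y_0]$ has the same rank as $H[X_1\cup f,Y_0]$, so the displayed row lies in the row space of the latter. That space contains $H(p_h,\cdot)$. It does not contain $H(p'_h,\cdot)$, because adding the rows of $h$ increases the rank by $\sigma^+=1$. Hence $H(z,p_h)=0$.
\end{proof}

Two choices of $y_f$ differ by a vector orthogonal to $V_f$, by the argument for Lemma~\ref{l.rows}\eqref{rows1}. So the following conditions do not depend on any choices. They are given by ranks of matrices formed from the entries of $H[X_0\cup f\cup Y_0]$, so each holds at every generic point or at none.

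\begin{definition}
We are in the \emph{exceptional case} if $\sigma^+=\sigma^-=1$ and the inner pair $f$ of a generic point of $\U_{2r_0+1}$ satisfies $P_f^+=P_f^-$ and $H(y_f,p_f)=0$.
\end{definition}

\section{Proof of the local-to-global theorem}\label{s4}

Our plan is to show that the block $H[f,g]$ has no more freedom when $f$ and $g$ are adjacent in the word than when they are far apart. A dimension count then shows that the letters $\ci$ have no effect. The exceptional case needs a separate argument.

\subsection{Tangent directions}

Let $H$ be a generic point of $\U_n$, and let $f<g$ be pairs. Let $X$ consist of $r$ pairs before $f$ and $r'$ pairs after $g$, and write $\bar X=I\cup X$. The matrix $H[\bar X\cup f\cup g]$ is a generic point of $\U_{r+r'+2}$, and so it lies on the variety
\[\A_{r,r'}=\V\big((\st\bu)^r\,\st\,\bu\bu\,\st\,(\bu\st)^{r'}\big).\]
Let $F_X(f,g)$ be the space of $2\times2$ matrices $B$ such that the direction that changes $H[f,g]$ by $B$ and $H[g,f]$ by $B^T$, and changes nothing else, is in the Zariski tangent space of $\A_{r,r'}$ at this point. Its dimension depends only on $r$ and $r'$. Let $d$ be the minimum of this dimension over all $r,r'\ge0$.

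\begin{lemma}\label{l.tan}
Let $B\in F_X(f,g)$.
\begin{enumerate}
\item\label{tan1} Let $H'$ be either $H$ or $H^{\{f,g\}}$. Then the sum of $H'[\bar X,f]\,JBJ\,H'[g,\bar X]$ and its transpose is tangent to $\U_{|X|}$ at $H'[\bar X]$.
\item\label{tan2} If $X$ contains the anchors and $f$ and $g$ are inner, then $B$ vanishes on $P_f^+\times V_g$ and on $V_f\times P_g^-$. In particular, $d\le\sigma^+\sigma^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=\{f,g\}$. By Lemma~\ref{l.limit}\eqref{lim2}, the map
\[H\mapsto H^R[\bar X]=H[\bar X]+H[\bar X,R](T^{-1}+H[R])^{-1}H[R,\bar X]\]
takes $\A_{r,r'}$ into $\U_{|X|}$. Differentiate it in the direction $B$, using the identity $H[\bar X,R](T^{-1}+H[R])^{-1}=H^R[\bar X,R]\,T$. The result is $t_ft_g$ times the vector in~\eqref{tan1} for $H'=H^R$. Tangency of that vector is a set of identities in $t_f$ and $t_g$. Setting both to zero gives the statement for $H'=H$.

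For~\eqref{tan2}, the submatrix with rows $X_1\cup f$ and columns $g\cup Y_0$ has rank at most $\rho(i_0+1,\infty)$ on $\A_{r,r'}$, with equality at $H$. So every tangent direction, viewed as a bilinear form, vanishes on the product of the left and right kernels of this submatrix. Each $v\in P_f^+$ is the $f$-component of a vector in the left kernel. Each $w\in V_g$ is the $g$-component of a vector in the right kernel, since the columns of $Y_0$ span the column space. Hence $v^TBw=0$. The other assertion is symmetric.
\end{proof}

\subsection{Growth of dimension}

Let $d'$ be the least transcendence degree of a block $H[f,g]$, with $f<g$, over the field generated by the entries outside this block and its transpose. The minimum is taken over all such blocks in generic points $H$ of all the varieties $\U_n$. Thus, in whatever order we reveal the blocks of a generic point of $\U_n$, each adds at least $d'$ to the transcendence degree.

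\begin{lemma}\label{l.dprime}
$\dim\U_n=d'\binom n2+O(n)$.
\end{lemma}

\begin{proof}
Only the upper bound needs proof. Suppose that the minimum is attained in $\U_m$. In a generic point of $\U_n$, first reveal the rows of the terminals, the rows of the first $m$ and last $m$ pairs, and all blocks whose two pairs are at distance at most $m$. These are $O(n)$ entries. Reveal the remaining blocks $H[f,g]$ in increasing order of distance. For each, we can form a copy of the minimising configuration from $f$, $g$, pairs between them, and some of the first $m$ and last $m$ pairs. All of its other entries are already revealed, so the block adds at most $d'$.
\end{proof}

\begin{proposition}\label{p.growth}
Outside the exceptional case, there is a constant $C$ such that $\dim\U_n\ge d\binom n2-Cn$ for all $n$.
\end{proposition}

\begin{proof}
Throughout, $H$ is a generic point of $\U_n$ for some sufficiently large $n$, and $m$ is an arbitrary large integer.

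First suppose that $\sigma^+=\sigma^-=2$, so that $\rho(i,\infty)=\rho(\infty,i)=2i$. By submodularity, $\rho$ is strictly increasing in each argument until it reaches its limit in that argument. It follows by induction that $\rho(m,m)\ge2m-1$ and $\rho(m+1,m)=2m$. Take $X<Q$ with $|X|=m+1$ and $|Q|=m$. The columns of $H[X,Q]$ are independent. So the map given by Lemma~\ref{l.tan}\eqref{tan1} embeds the direct sum of the spaces $F_X(f,g)$, over all $f<g$ in $Q$, in the tangent space of $\U_{m+1}$ at a generic point. Hence $\dim\U_{m+1}\ge d\binom m2$, as required.

Otherwise, by reversing the order if $\sigma^+>\sigma^-$, we may assume that $\sigma^+\le1$. There is nothing to prove if $d=0$. By Lemma~\ref{l.tan}\eqref{tan2}, we may therefore assume that $\sigma^+=1$ and $1\le d\le\sigma^-$. By Lemma~\ref{l.dprime}, it suffices to show that $d'\ge d$.

\begin{sublemma}
If $d=2$, then $d'\ge2$.
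\end{sublemma}

Here $\sigma^-=2$. Take sets of pairs $X_0<L<Q_1<Q_2<R<Y_0$ with $|L|=|Q_1|=|R|=m$, and with $Q_2$ so large that $H[Q_2,R]$ has rank $2m$. Let $X=X_0\cup L\cup R\cup Y_0$.

Consider the rank of the columns $Hp_f$, for $f\in Q_1$, restricted to a set $L'$ of pairs between $X_0$ and $Q_1$. It depends only on $|L'|$, and it reaches $m$ because $\rho(\infty,m)=2m$. By submodularity it increases strictly until then. So these $m$ columns are independent on $L$.

For $f\in Q_1$ and $g\in Q_2$, the space $F_X(f,g)$ has dimension at least two. It therefore consists of all matrices that vanish on $P_f^+\times V_g$. By Lemma~\ref{l.tan}\eqref{tan1}, the restriction of $Hp_f\wedge Hv$ to $\bar X$ is tangent to $\U_{|X|}$ for every $v\in V_{Q_2}$. Its $(L,R)$-block is
\[(Hp_f)_L\,(Hv)_R^T+(Hv)_L\,(Hp_f)_R^T.\]
By Lemma~\ref{l.rows}\eqref{rows1}, the vectors $(Hp_f)_R$ lie in a space of dimension at most $2i_0$. Working modulo this space, we see that the displayed blocks span a space of dimension at least $m(2m-2i_0)$. The transcendence degree of $H[L,R]$ is at least this large. Revealing next the blocks within $L$ and within $R$, we obtain
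\[m(2m-2i_0)+2d'\binom m2\le\dim\U_{2m+2r_0}=2d'm^2+O(m).\]
Hence $d'\ge2$.

\begin{sublemma}
If $d=1$, then $d'\ge1$.
\end{sublemma}

Let $Q$ be a set of $m$ consecutive inner pairs. By Lemma~\ref{l.rows}\eqref{rows2} and its mirror image, there is a set $X$ of pairs outside $Q$ such that the kernel of $H[X,Q]$ is contained in $\bigoplus_{f\in Q}(P_f^+\cap P_f^-)$. By choosing a basis of rows, we may assume that $X$ consists of the anchors and at most $2m$ other pairs. We will show that $\dim\U_{|X|}\ge\binom{m-2i_0}2$. By Lemma~\ref{l.dprime}, this forces the integer $d'$ to be positive.

If $P_f^+\cap P_f^-=0$, then the columns of $H[X,Q]$ are independent, and Lemma~\ref{l.tan}\eqref{tan1} supplies $\binom m2$ independent tangent vectors.

So suppose that $P_f^+=P_f^-$. Since we are outside the exceptional case, $H(y_f,p_f)\ne0$ for each $f\in Q$. By Lemma~\ref{l.rows}\eqref{rows3}, the matrix $(H(p_f,p_g))_{f,g\in Q}$ is the sum of a non-singular diagonal matrix and the matrix $(H(y_f,p_g))$. The latter has rank at most $2i_0$, so the sum has rank at least $m-2i_0$.

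We claim that shifting at a pair $h\in Q-f$ and then deleting $h$ leaves the line $P_f^+=P_f^-$ unchanged. Indeed, by~\eqref{e.one} and Lemma~\ref{l.rows}\eqref{rows1}, this preserves $P_f^+$ if $h>f$, and it preserves $P_f^-$ if $h<f$. The two lines still coincide because the new matrix is again generic.

For $f<g$ in $Q$, apply Lemma~\ref{l.tan} to the generic point $H^{Q-\{f,g\}}[\bar X\cup f\cup g]$. Its space $F_X(f,g)$ is non-zero, and so is spanned by $(Jp_f)(Jp_g)^T$. Hence $a_f\wedge a_g$ is tangent to $\U_{|X|}$ at the generic point $H^Q[\bar X]$, where
\[a_f=H^Q[\bar X,Q]\,p_f=H[\bar X,Q]\,(1+TH[Q])^{-1}p_f.\]
The kernel of $H[\bar X,Q]$ lies in the span of the vectors $p_g$. So the rank of the vectors $a_f$ is at least that of the matrix whose $(g,f)$-entry is $p_g^TJ$ times the $g$-component of $(1+TH[Q])^{-1}p_f$. This entry is $t_gH(p_g,p_f)$ plus terms of higher order. The rank is therefore at least $m-2i_0$, and the vectors $a_f\wedge a_g$ span a space of dimension at least $\binom{m-2i_0}2$.
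\end{proof}

\subsection{Closing the gaps}

\begin{proposition}\label{p.close}
We are in the exceptional case.
\end{proposition}

\begin{proof}
Suppose not. Choose $r$ and $r'$ attaining the minimum $d$. Choose $b$ so that every $\st$ in the word defining $\A_{r,r'}$ may be replaced by $\ci^b$, and put $n_1=(r+r'+1)(b+1)$. A word is \emph{framed} if it has the form $\bu^{n_1}\omega\,\bu^{n_1}$. Its first $n_1$ and last $n_1$ pairs form its \emph{frame} $\Gamma$.

\begin{sublemma}\label{sub.block}
Let $H$ be a generic point for a framed word, and let $f<g$ be pairs outside $\Gamma$. Then $H[f,g]$ has transcendence degree at most $d$ over the entries of $H[I\cup\Gamma\cup f]$ and $H[I\cup\Gamma\cup g]$.
\end{sublemma}

Keep $f$, $g$, and $r+r'$ suitably spaced pairs of the frame. We obtain a generic point of an irreducible variety $\V$ with $\U_{r+r'+2}\subseteq\V\subseteq\A_{r,r'}$. Consider the projection of $\V$ that forgets the block $[f,g]$. Its fibre through a generic point of $\U_{r+r'+2}$ has a tangent space of dimension at most $d$ at that point. Every component of every non-empty fibre has at least the dimension of the generic fibre. Thus~\ref{sub.block} holds.

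Let $\alpha$ be a word beginning with $\bu^{n_1}$ and let $\beta$ be a word ending with $\bu^{n_1}$, with $m$ letters $\bu$ between them. Define
\[c(\alpha,\beta)=\dim\V(\alpha\,\st\,\bu\,\st\,\beta)-\dim\V(\alpha\,\st\,\beta)-dm.\]
So $c(\alpha,\beta)+dm$ is the transcendence degree of the rows of the middle pair over all other entries. The value of $c$ is unchanged if we replace each $\st$ within $\alpha$ and $\beta$ by a long run of letters $\ci$, or add letters $\ci$ at their inner ends. By~\ref{sub.block}, changing a letter $\ci$ to $\bu$ does not increase $c$.

\begin{sublemma}\label{sub.lower}
We have $c(\alpha,\beta)\ge-C$, where $C$ is as in Proposition~\ref{p.growth}.
\end{sublemma}

Add $j$ middle pairs one at a time. By the monotonicity just noted,
\[\dim\V(\alpha(\st\bu)^j\st\beta)\le\dim\V(\alpha\,\st\,\beta)+j\,c(\alpha,\beta)+d\binom{m+j}2-d\binom m2.\]
The left-hand side is at least $\dim\U_{m+j}$, and hence at least $d\binom{m+j}2-C(m+j)$. Letting $j$ tend to infinity proves~\ref{sub.lower}.

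Therefore $c$ has a minimum value $c_0$. By monotonicity, $c_0=c(\bu^{n_0},\bu^{n_0})$ for some $n_0\ge n_1$. Choose $b'$ so that
\begin{equation}\label{e.bprime}
\V(\bu^{n_0}\ci^{b'}\bu\,\ci^{b'}\bu^{n_0})=\V(\bu^{n_0}\st\,\bu\,\st\,\bu^{n_0}).
\end{equation}
Put $n=n_0+b'$, and choose $w\ge1$ so that $\V(\bu^n\ci^w\bu^n)=\V(\bu^n\st\,\bu^n)$. We compare the varieties
\[\V_1=\V(\bu^n(\st\bu)^w\st\,\bu^n)\ \subseteq\ \V_2=\V(\bu^{n}\bu^w\bu^n)\]
with the number
\[D=\dim\V(\bu^n\st\,\bu^n)+\sum_{i=0}^{w-1}\big(c_0+d(2n+i)\big).\]

Adding the $w$ middle pairs one at a time, the minimality of $c_0$ gives $\dim\V_1\ge D$.

Now take a generic point of $\V_2$. Its restriction to the terminals and the outer $2n$ pairs has transcendence degree $\dim\V(\bu^n\st\,\bu^n)$. Reveal the middle pairs in turn, and suppose that $i$ of them precede $f$. By~\eqref{e.bprime}, the entries joining $f$ to itself, to the terminals and to the outermost $2n_0$ pairs add at most $c_0+2dn_0$. By~\ref{sub.block}, the block joining $f$ to each of the other $2b'+i$ revealed pairs adds at most $d$. Hence $\dim\V_2\le D$.

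Since $\V_2$ is irreducible, $\V_1=\V_2$. Shifting at every pair and deleting it gives $\V(\emptyset)=\V(\st)\subseteq\V(\ci)$. But $\varphi$ vanishes on $\V(\ci)$ and not on $\V(\emptyset)$, a contradiction.
\end{proof}

\subsection{The exceptional case}

We need the following finiteness theorem.

\begin{theorem}[Cohen~\cite{Coh}, Hillar and Sullivant~\cite{HS}]\label{t.cohen}
Consider the polynomial ring over a field in variables $u_{i,f}$, where $1\le i\le m$ and $f\in\mathbb N$. Let the strictly increasing maps $\mathbb N\to\mathbb N$ act on the second index. Then every ascending chain of ideals closed under this action stabilises.
\end{theorem}

The conclusion persists if we add finitely many variables fixed by the action, since the resulting ring is an equivariant quotient of a ring of the stated form.

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Proposition~\ref{p.close}, it remains to rule out the exceptional case. Let $H$ be a generic point of $\V(\bu^{n}\bu^s\bu^{n})$. We can fix $n$, independently of $s$, and choose widely spaced anchors among the outer $2n$ pairs, so that the terminals, the anchors and any one middle pair form a generic point of $\U_{2r_0+1}$. Let $I'$ consist of $I$ and the indices of the outer $2n$ pairs.

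For each middle pair $f$, we have $P_f^+=P_f^-$ and $H(y_f,p_f)=0$. Use a basis $p_f,p'_f$ of $V_f$ with $p_f^TJp'_f=1$. This change of basis preserves $J$, so it does not affect any $H^R[I]$. Let $u_f$ and $u'_f$ be the restrictions of $Hp_f$ and $Hp'_f$ to $I'$, and let $y'_f\in V_{Y_1}$ witness that $p_f\in P_f^-$.

By Lemma~\ref{l.rows}\eqref{rows3}, the alternating matrix $(H(p_f,p_g))$ on the middle pairs equals $(H(y_f,p_g))$, so it has rank at most $2i_0$. It can therefore be written as $(\langle w_f,w_g\rangle)$, for vectors $w_f$ of length $2i_0$ and the standard symplectic form. Using Lemma~\ref{l.rows}\eqref{rows1} and its mirror image, for middle pairs $f<g$ we have
\begin{equation}\label{e.univ}
\begin{gathered}
H(p_f,p_g)=\langle w_f,w_g\rangle,\qquad H(p_f,p'_g)=y_f^Tu'_g,\qquad H(p'_f,p_g)=(y'_g)^Tu'_f,\\
H(p_f,p'_f)=h_f,\qquad H(p'_f,p'_g)=\delta_{fg},
\end{gathered}
\end{equation}
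where the last two equations define $h_f$ and $\delta_{fg}$.

We now regard these quantities as indeterminates. Let $\Lambda$ be the polynomial ring over $\FF$ in the entries of $H[I']$ and, for each $f\in\mathbb N$, the coordinates of $u_f,u'_f,y_f,y'_f,w_f$, the variable $h_f$, and a marker variable $\mu_f$. For a finite set $Q\subseteq\mathbb N$, the formulas~\eqref{e.univ} define a paired matrix over $\Lambda[\delta]$ whose middle pairs are indexed by $Q$. Shift it at all of its pairs, evaluate $\varphi$ on the terminals, and multiply by $\Delta^{\deg\varphi}$. By~\eqref{e.pf}, the result $\Theta_Q$ is a polynomial in the variables $t_e$ with coefficients in $\Lambda[\delta]$.

We claim that the degree of $\Theta_Q$ in the variables $\delta_{fg}$ has a bound $D$ that is independent of $Q$. Expand one of the Pfaffians in~\eqref{e.pf} as a sum over perfect matchings of its indices, and group the terms by the set of indices $p_f$ that are matched among themselves. A group in which this set has more than $2i_0$ elements is a multiple of a Pfaffian of $(\langle w_f,w_g\rangle)$ of that order, and so is zero. The indices $p_f$ and $p'_f$ are equal in number. Hence each remaining term has at most $i_0+|I'|/2$ factors $\delta_{fg}$, and the claim follows.

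Let $\mathcal M$ be the $\Lambda$-module of polynomials of degree at most $D$ in the $\delta_{fg}$. Let $\mathcal M_s$ be the submodule generated by the coefficients of $\mu^Q\Theta_Q$, over all $Q$ with $|Q|\le s$. These submodules form an ascending chain, and each is closed under increasing maps.

This chain stabilises. To see this, write each monomial $\delta_{f_1g_1}\cdots\delta_{f_\ell g_\ell}$ with its factors in lexicographic order, and replace it by $\varepsilon^{2(D-\ell)}\prod_{i\le \ell}v_{i,f_i}v'_{i,g_i}$, in new variables. This embeds $\mathcal M$ equivariantly in the part of $\Lambda[\varepsilon,v,v']$ of degree $2D$ in the new variables. A submodule is the degree $2D$ part of the ideal it generates, so Theorem~\ref{t.cohen} applies.

Choose $s$ with $\mathcal M_s=\mathcal M_{s-1}$, and let $H$ have middle pairs $1,\dots,s$. Evaluate the indeterminates at their values in $H$, with $\mu_f=1$ for $f\le s$, and set every variable with a larger index to zero. Consider a generator of $\mathcal M_{s-1}$ coming from a set $Q$. If $Q\not\subseteq\{1,\dots,s\}$, then it vanishes because of a marker. Otherwise $Q$ omits a middle pair, and the generator vanishes by Lemma~\ref{l.limit}, since $\varphi$ vanishes on $\V(\ci^i)$ for all $i\ge1$. Hence $\Theta_{\{1,\dots,s\}}$ also evaluates to zero. This says that $\varphi$ vanishes at a generic point of $\V(\emptyset)$, a contradiction.
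\end{proof}

\section{Polynomial constraints on parity bases}\label{s5}

In this section every parity system comes from Example~\ref{ex.graph} or Example~\ref{ex.mat}. Edmonds' matching and matroid intersection algorithms tell us whether it has a parity basis, and we may assume that it does.

\subsection{Finding a stable point}

Suppose that the vertex set of a graph is partitioned into $T_1$, $T_2$ and $R$, with $|T_1|=|T_2|$. A \emph{perfect path-matching} consists of $|T_1|$ vertex-disjoint paths from $T_1$ to $T_2$, together with a perfect matching of the vertices that are on none of the paths.

\begin{theorem}[Cunningham and Geelen~\cite{CG}]\label{t.cg}
There is a deterministic polynomial-time algorithm that finds a perfect path-matching or decides that none exists.
\end{theorem}

\begin{lemma}\label{l.stable}
Fix $N$. In polynomial time we can find a list of determinants with entries affine in $x$, including $\det M(x)$, and for each of them a point of $\GF^E$ at which it is non-zero, such that $H_a$ is $N$-stable whenever all of them are non-zero at $a$.
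\end{lemma}

\begin{proof}
Suppose first that the system comes from a graph. Then $H_x[X,Y]$ is a submatrix of $M(x)^{-1}$, possibly with repeated rows and columns. By Jacobi's identity for complementary minors, it suffices to list those minors of $M(x)$ of order at least $n-2N$ that are not identically zero.

Consider the minor with rows $R\cup T_1$ and columns $R\cup T_2$, where $R$, $T_1$ and $T_2$ are disjoint. Each term in its expansion consists of paths from $T_1$ to $T_2$ and directed cycles in $R$. Terms containing a cycle of length at least three cancel in pairs, on reversing the first such cycle. The remaining terms correspond to the perfect path-matchings of the subgraph induced by $R\cup T_1\cup T_2$. If there is none, then the minor is zero. Otherwise Theorem~\ref{t.cg} finds one. Its edge set contains no other perfect path-matching, so the minor equals $1$ at the indicator vector of that set.

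Now suppose that the system comes from $B_1$ and $B_2$. Let $L=B_1\operatorname{diag}(x)B_2^T$ and $C=B_2^TL^{-1}B_1$. Then $\det M(x)=(\det L)^2$ and $\rk H_x[X,Y]=\rk C[X,Y]+\rk C[Y,X]$. Writing $B_i[X]$ for a set of columns, when $|X|=|Y|$ we have
\[\det L\,\det C[X,Y]=\det\begin{pmatrix}L&B_1[Y]\\B_2[X]^T&0\end{pmatrix}=\sum_Px^P.\]
The sum is over the sets $P\subseteq E-(X\cup Y)$ for which $P\cup Y$ is a basis of $B_1$ and $P\cup X$ is a basis of $B_2$. Matroid intersection finds such a set if there is one, and the determinant equals $1$ at its indicator vector. We list $\det M(x)$ and all non-zero determinants of this form with $|X|\le N$.
\end{proof}

\subsection{Monomials in few variables}

Fix $k$, and choose $j$ so that
\[\binom{4j^2+j+6k}{6k}<2^j.\]
Let $C$ be a paired matrix with $j$ pairs and no terminals, and let $T$ be the matrix used to shift it at all of its pairs. Let $\mathcal L(C)$ be the span, over the field of $C$, of the rational functions $\det(1+CT)\,\mu$, where $\mu$ is a monomial of degree at most $6k$ in the variables $t_e$ and the entries of $(1+CT)^{-1}$. Then $\dim\mathcal L(C)<2^j$. We say that $C$ is \emph{bad} if $\prod_et_e^2\in\mathcal L(C)$.

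After multiplying by $\det(1+CT)^{6k}$ and taking coefficients in $t$, badness becomes the equality of the ranks of two matrices whose entries are fixed polynomials over $\GF$ in the entries of $C$. Let $\Phi$ be the finite set of minors of these two matrices. Whether $C$ is bad depends only on which members of $\Phi$ vanish at $C$.

\begin{lemma}\label{l.notbad}
The shift of $C$ at all of its pairs is not bad.
\end{lemma}

\begin{proof}
Let $C$ have entries in $\KK$, and write its shift as $C'=(1+C\Sigma)^{-1}C$, where $\Sigma$ has blocks $s_eJ$. Put $u_e=s_e+t_e$ and $U=\Sigma+T$. Then $1+C'T=(1+C\Sigma)^{-1}(1+CU)$. It follows that $\mathcal L(C')$ lies in the $\KK(s)$-span of $\mathcal L(C)$, with the latter written in the variables $u_e$.

If $C'$ were bad, then this span would contain $\prod_e(u_e^2+s_e^2)$. The fields $\KK(s)$ and $\KK(u)$ are linearly disjoint over $\KK$, and distinct monomials in $s$ are linearly independent. Hence $\mathcal L(C)$ would contain all $2^j$ monomials $(u^A)^2$, which is impossible.
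\end{proof}

\begin{proposition}\label{p.point}
For fixed $k$, we can find in polynomial time a finite field $\KK$ and a point $a\in\KK^E$ such that $M(a)$ is non-singular and, for all $\varphi\in\Phi$ and all $Z\subseteq E$ with $|Z|=j$,
\[\varphi(H_a[Z])=0\quad\text{implies}\quad\varphi(H_a^E[Z])=0.\]
\end{proposition}

\begin{proof}
For $\varphi\in\Phi$, expand $\det(1+CT)^{\deg\varphi}\varphi((1+CT)^{-1}C)$ as a polynomial in $t$. Its coefficients are polynomials in the entries of $C$. Let $\Phi'$ be the finite set of all such coefficients, and let $N$ satisfy Theorem~\ref{t.main} for every member of $\Phi'$. Then $N$ depends only on $k$.

Make a list consisting of the determinants from Lemma~\ref{l.stable} and the polynomials $(\det M(x))^{\deg\varphi}\varphi(H_x[Z])$, for all $\varphi\in\Phi$ and all $Z$. The sum of their degrees is polynomially bounded. Construct a field $\KK$ of polynomial size with more elements than this bound.

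We first make the determinants non-zero, one at a time. If some are non-zero at $a$ and the next is non-zero at $a'$, then all of these are non-zero at some $\KK$-point of the line through $a$ and $a'$.

We then repeat the following step for as long as possible: by exhaustive search, change at most $N+j$ coordinates of $a$ so that the set of listed polynomials that are non-zero at $a$ is replaced by a strict superset. There are polynomially many steps, and each takes polynomial time. At the end $H_a$ is $N$-stable.

Suppose that $\varphi(H_a[Z])=0$, and let $R\subseteq E-Z$ with $|R|\le N$. Then $\varphi(H_a^{R\cup Z}[Z])=0$. Otherwise the product of the corresponding listed polynomial with all those that are non-zero at $a$ would be a non-zero polynomial of degree less than $|\KK|$ in the coordinates $R\cup Z$, and another step would be possible.

So each member of $\Phi'$ arising from $\varphi$ vanishes at $H_a^R[Z]$ for all such $R$. Apply Theorem~\ref{t.main}, with the indices of $Z$ as terminals. These members of $\Phi'$ vanish at $H_a^{E-Z}[Z]$, which means that $\varphi(H_a^E[Z])=0$.
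\end{proof}

\begin{proposition}\label{p.small}
Let $a$ be as in Proposition~\ref{p.point}, and let $q$ have degree at most $k$. If $f_q\ne0$, then $f_q(a+1_S)\ne0$ for some $S\subseteq E$ with $|S|<j$, where $1_S$ is the indicator vector of $S$.
\end{proposition}

\begin{proof}
The polynomial $f_q(a+t)$ is multilinear. Choose $S$ minimal such that $t^S$ has a non-zero coefficient $c$. When $t$ is supported on $S$, we have $f_q(a+t)=c\,t^S$. So it suffices to show that $|S|<j$.

Otherwise take $Z\subseteq S$ with $|Z|=j$. Work over the field generated by $\KK$ and the variables $t_e$ with $e\in S-Z$, and let $C=H_a^{S-Z}[Z]$. By~\eqref{e.shift}, every entry of $H_a^S$ has degree at most two in the variables $t_e$, for $e\in Z$, and the entries of $(1+CT)^{-1}$. Squaring~\eqref{e.fq} and using~\eqref{e.trans}, we find that $f_q(a+t)^2\in\mathcal L(C)$. Thus $C$ is bad.

Now $C$ is a specialisation of $H_a^E[Z]$, and it specialises to $H_a[Z]$. By Proposition~\ref{p.point}, the same members of $\Phi$ vanish at all three matrices. Hence $H_a^E[Z]$ is bad. But this is the shift of $H_a^{E-Z}[Z]$ at all of its pairs, contrary to Lemma~\ref{l.notbad}.
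\end{proof}

\subsection{Representative families}

\begin{theorem}\label{t.rep}
For each $k$, there is a deterministic polynomial-time algorithm for the following task. Given a graph, find a family $\mathcal P$ of perfect matchings such that every polynomial over $\GF$ of degree at most $k$ that vanishes on $\mathcal P$ vanishes on all perfect matchings. The same holds for the common bases of two binary matroids, and for the feasible sets of a binary delta-matroid, when these are given by representations.
\end{theorem}

\begin{proof}
By Examples~\ref{ex.graph} and~\ref{ex.mat}, it suffices to consider parity bases. We may take all polynomials to be multilinear. We can evaluate $f_q$ in polynomial time, since $f_q=\sum_Aq_Ax^A\partial^A\Pf M(x)$ and each derivative of the multilinear polynomial $\Pf M(x)$ is a sum of at most $2^k$ of its values. So Propositions~\ref{p.point} and~\ref{p.small} allow us to decide whether $q(P)=1$ for some parity basis $P$. If so, we find such a basis by deleting elements of $E$ for as long as the answer remains positive.

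Start with $\mathcal P=\emptyset$. Compute a basis of the space of multilinear polynomials of degree at most $k$ that vanish on $\mathcal P$, and test each of its members. If one is non-zero on a parity basis $P$, then add $P$ to $\mathcal P$ and repeat. The dimension of the space drops each time, so there are $O(|E|^k)$ rounds.
\end{proof}

\section{Pfaffian graphs and embedded graphs}\label{s6}

\begin{theorem}\label{t.pfaff}
There is a deterministic polynomial-time algorithm that decides whether a graph is Pfaffian and, if it is, finds a Pfaffian orientation. There is also one that decides whether a given orientation is Pfaffian.
\end{theorem}

\begin{proof}
Place the vertices $1,\dots,n$ in order around a circle, and draw the edges as chords. For a perfect matching $P$, let $\operatorname{cr}(P)$ be the number of pairs of its edges that cross. Describe an orientation by setting $o_e=1$ if $e$ is directed from its larger end to its smaller end, and $o_e=0$ otherwise. In the Pfaffian of the skew-symmetric adjacency matrix, the sign of $P$ is $-1$ to the power $\operatorname{cr}(P)+\sum_{e\in P}o_e$. So the orientation is Pfaffian if and only if there is some $o_0\in\GF$ such that
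\begin{equation}\label{e.sign}
\operatorname{cr}(P)+\sum_{e\in P}o_e+o_0\equiv0\pmod2
\end{equation}
for every perfect matching $P$.

For fixed $o$, the left-hand side is a polynomial of degree at most two in the indicator vector of $P$. Let $\mathcal P$ be the family given by Theorem~\ref{t.rep} for $k=2$. Then~\eqref{e.sign} holds for all perfect matchings if and only if it holds for those in $\mathcal P$. This is a system of polynomially many linear equations in $o$, which we can check or solve by Gaussian elimination.
\end{proof}

By Norine's theorem~\cite{Nor}, we can therefore also decide in polynomial time whether a graph has a plane drawing in which every perfect matching crosses itself an even number of times. Constraints of higher degree give further consequences, such as the following.

\begin{corollary}
Fix $\ell$. Given non-negative integer weights and an integer $r$, we can decide in deterministic polynomial time whether two binary matroids have a common basis whose weight is congruent to $r$ modulo $2^\ell$. The same holds for a perfect matching of a graph, and for a spanning quasi-tree of a ribbon graph.
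\end{corollary}

\begin{proof}
By Lucas' theorem, the binary digit of the weight $w(P)$ in position $i$ is $\binom{w(P)}{2^i}$ modulo two. As a function of the indicator vector of $P$, this is a multilinear polynomial of degree at most $2^i$ with integer coefficients. Hence the indicator function of the congruence has degree less than $2^\ell$. It suffices to evaluate it on the family given by Theorem~\ref{t.rep}.
\end{proof}

\begin{remark}
The exponent of the running time depends on the integer $N$ of Theorem~\ref{t.main}. Our proof shows that $N$ exists but gives no value for it, and it gives no structural description of Pfaffian graphs. The special form of the parity system was used only in Lemma~\ref{l.stable} and in testing for a parity basis. An extension of that lemma to all parity systems would extend Theorem~\ref{t.rep} to the binary matroid parity problem.
\end{remark}

\end{document}
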